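\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\io}{\iota}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\pd}{\partial}
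\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\supp}{supp}
\newcommand\step[1]{\smallskip\noindent{\em #1.}}

\begin{document}

\title[Exceptional holonomy on open manifolds]{Approximation theorems
for torsion-free structures and exceptional holonomy on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected open manifold of dimension 7 (respectively, 8)
carries a Riemannian metric with holonomy $G_2$ (respectively,
$\Spin(7)$) if and only if it is spin. In fact, every $G_2$- or
$\Spin(7)$-structure on such a manifold is homotopic to a torsion-free
one with full holonomy whose parallel forms lie in arbitrarily
prescribed cohomology classes. The metrics are not claimed to be
complete, and in general they cannot be. The main tool is a nonlinear
approximation theorem that extends a torsion-free structure, up to a
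small error, from a compact domain to a neighborhood of its union with a
hypersurface. In dimension 7 we also need a flexibility theorem for the
constraint equations on the hypersurface. As a by-product, every spin
6-manifold admits a half-flat $\SU(3)$-structure.
\end{abstract}
\maketitle

\section{Introduction}

The metrics with holonomy contained in $G_2$ or $\Spin(7)$ arise from
the solutions of the system
\begin{equation}\label{TF}
d\Om=0\,,\qquad \Om(x)\in\cO\quad\text{for all }x\in M\,,
\end{equation}
on a manifold $M$ of dimension $n=7$ or $8$, where $\cO$ is a certain
orbit of exterior forms. To describe it, consider the forms on $\RR^7$
\begin{gather*}
\om_1:=e^{45}+e^{67}\,,\qquad \om_2:=e^{46}-e^{57}\,,\qquad
\om_3:=-e^{47}-e^{56}\,,\\
\vp_0:=e^{123}+e^1\wedge\om_1+e^2\wedge\om_2+e^3\wedge\om_3\,,\\
\psi_0:=*\vp_0=e^{4567}+e^{23}\wedge\om_1+e^{31}\wedge\om_2
+e^{12}\wedge\om_3\,.
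\end{gather*}
We set
\begin{align*}
\Om_0&:=(\vp_0,\psi_0)\,, & \La&:=\La^3\oplus\La^4\,, & G&:=G_2
&&\text{if }n=7\,,\\
\Om_0&:=e^0\wedge\vp_0+\psi_0\,, & \La&:=\La^4\,, & G&:=\Spin(7)
&&\text{if }n=8\,.
\end{align*}
The stabilizer of $\Om_0$ in $\GL(n)$ is $G\subset \mathrm{SO}(n)$, and
$\cO\subset\La$ is its orbit. A {\em $G$-structure} is a smooth section
of $\La$ with values in $\cO$, and it determines a metric. It is
{\em torsion-free} if it solves~\eqref{TF}. In that case $\Om$ is
parallel, the holonomy is contained in $G$ and the metric is
Ricci-flat~\cite{Bryant,Joyce}.

\subsection{Metrics with exceptional holonomy on open manifolds}

The basic existence problem in the subject is to decide which manifolds
carry a metric with holonomy~$G$. Local examples are due to
Bryant~\cite{Bryant}, complete ones to Bryant and Salamon~\cite{BS} and
compact ones to Joyce~\cite{Joyce}. Many more have been found since
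(see e.g.~\cite{CHNP,FHN}). The global constructions rely on symmetry
or on a degenerate limit, and they produce manifolds of a special kind.

Our objective is to solve this problem for open (that is, noncompact and
boundaryless) manifolds, with no condition at infinity:

\begin{theorem}\label{T.main}
Let $M$ be a connected open manifold of dimension $7$ or $8$. Take a
$G$-structure on $M$ and a class $a$ in $H^3(M;\RR)\oplus H^4(M;\RR)$
if $n=7$, or in $H^4(M;\RR)$ if $n=8$. Then the $G$-structure is
homotopic to a torsion-free $G$-structure $\Om$ such that:
\begin{enumerate}
\item The cohomology class of $\Om$ is $a$.
\item The holonomy group of the metric of $\Om$ is equal to $G$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C.spin}
A connected open manifold of dimension $7$ (respectively, $8$) admits a
metric with holonomy $G_2$ (respectively, $\Spin(7)$) if and only if it
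is orientable and spin.
\end{corollary}

Let us compare this with what was known. An open parallelizable
$n$-manifold can be immersed in an $n$-ball~\cite{Hirsch61}, so it
inherits a metric from a local example. Gromov's $h$-principle for open
manifolds~\cite{Gromov,EM} gives $G_2$-structures with $d\vp=0$, and
others with $d\psi=0$. It also gives closed forms with values close
to~$\cO$. It does not apply to~\eqref{TF}, because $\cO$ has
codimension 35 or 27 and the solutions are real analytic.

The closest results concern products $Y\times\RR$. Analytic data on $Y$
that satisfy certain constraints can be evolved into a torsion-free
structure~\cite{Hitchin,Bryant10,AMM}. For $n=8$ the data are a coclosed
$G_2$-structure on $Y$, and these exist in every homotopy class by the
$h$-principle of Crowley and Nordstr\"om~\cite{CN}. For $n=7$ the data
are a half-flat $\SU(3)$-structure, which is not an open condition on
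closed forms. To our knowledge, existence was not known in general even
for products in dimension~7, nor beyond products and pullbacks of
particular examples in dimension~8.

\subsection{Approximation theorems for torsion-free structures}

We follow the strategy that Enciso and Peralta-Salas~\cite{EP} used to
construct quantum vortex reconnections. They encode the desired
topology in Cauchy data on a noncharacteristic hypersurface. They then
pass from a local to a global solution using an approximation theorem,
which they prove by duality and unique continuation, and they handle
the nonlinearity by rescaling to an almost linear regime. Here the
Cauchy data will be placed on spheres that cover the $(n-1)$-skeleton
of~$M$. The solutions that emanate from two intersecting spheres do not
match, and the following theorem is what permits us to merge them:

\begin{theorem}\label{T.approx}
Let $M$ be as above and let $W\subset M$ be a compact connected domain
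with smooth boundary. Let $\Si$ be a closed connected two-sided
hypersurface that meets $W$ and is transverse to $\pd W$, and set
$K:=W\cup\Si$. Suppose that $\Om$ is a smooth closed section of $\La$,
defined near $K$, that takes values in $\cO$ on a neighborhood of $W$
and at the points of $\Si$. If $n=7$, assume that its metric has no
nonzero local Killing fields near~$W$. Then, for any $k$ and $\eta>0$,
there is a torsion-free $G$-structure $\Om'$ on a neighborhood of $K$
such that $\Om'-\Om$ is exact and
\[
\|\Om'-\Om\|_{C^k(W)}+\|\Om'-\Om\|_{C^0(K)}<\eta\,.
\]
\end{theorem}

For $n=8$ the linearized equation is underdetermined elliptic, and the
duality argument of~\cite{EP} adapts easily. For $n=7$ there are two new
difficulties. The first is a Bianchi identity, because of which the
adjoint equation has many solutions supported in~$K$. We show that all
of them are infinitesimal diffeomorphisms. The second is that the data
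on $\Si$ must satisfy seven nonlinear constraints. We solve these at a
small scale, where the linearized constraints have a finite-dimensional
cokernel, and we remove the cokernel with the quadratic term.

Several ingredients come from elsewhere. Alternating extension along
cells with Mergelyan-type approximation is the usual scheme of Oka
theory~\cite{Forstneric}. Compactly supported corrections of constraint
equations, and the role of Killing fields in them, are familiar from
general relativity~\cite{CS}. So are the use of the nonlinearity to
overcome linear obstructions~\cite{CR,MOT} and the use of kernels
supported in cones~\cite{MOT}, which goes back to
Smith~\cite{Smith}.

\subsection{Organization of the paper}

Section~\ref{S.linear} contains some linear algebra and a parametrix
with controlled support. In Section~\ref{S.constraints} we solve the
constraint equations; this is only needed when $n=7$.
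Theorem~\ref{T.approx} is proved in Section~\ref{S.approx} and
Theorem~\ref{T.main} in Section~\ref{S.proof}. In
Section~\ref{S.remarks} we discuss consequences and limitations. A
computation with the quadratic part of the constraints is deferred to
an Appendix.

\section{Restriction to hyperplanes and operators of finite type}
\label{S.linear}

By a {\em potential} we mean a section $u$ of $\La^2\oplus\La^3$ if
$n=7$, or of $\La^3$ if $n=8$, so that $du$ is a section of $\La$. If
$H$ is a hyperplane or a hypersurface, $\Om|_H\in\La_H$ denotes the
pullback of $\Om$ to~$H$.

We will use the following standard facts~\cite{Bryant,Joyce}. The group
$G$ acts transitively on the unit sphere. The $\GL(7)$-orbits of $\vp_0$
and $\psi_0$ are open. Hence, for $n=7$, $\cO$ is the graph of the
equivariant map $\Theta(\vp):=*_\vp\vp$, defined on the open set of
positive 3-forms. Its derivative at $\vp$ is
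$J=*_\vp(\frac43\pi_1+\pi_7-\pi_{27})$, so
$\chi\wedge J\chi'=\chi'\wedge J\chi$ for all 3-forms $\chi,\chi'$.
Orbits of real algebraic actions, such as $\cO$, are embedded
submanifolds.

By transitivity it suffices to consider one hyperplane. We take
$H:=\ker e^1$ if $n=7$ and $H:=\ker e^0$ if $n=8$, and write
$w_0:=\Om_0|_H$.

\begin{lemma}\label{L.alg}
The restriction $\Om\mapsto\Om|_H$ is a submersion from $\cO$ onto the
orbit $\cO_H:=\GL(H)\,w_0$. If $n=8$, this orbit is open. If $n=7$,
then:
\begin{enumerate}
\item For all vectors $V$ and 3-forms $\chi$,
\begin{equation}\label{identity}
\io_V\vp_0\wedge J\chi=\io_V\psi_0\wedge\chi\,.
\end{equation}
\item $\cO_H$ has codimension $7$. Its tangent space at $w_0$ is the
kernel of the surjective map $\ell:\La_H\to(\RR^7)^*$ given by
\[
\langle\ell(\rho,\si),V\rangle\, e^{234567}:=
(\io_V\psi_0)|_H\wedge\rho-(\io_V\vp_0)|_H\wedge\si\,.
\]
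\item The map $V\mapsto\xi\wedge\io_V\vp_0$ is injective on $\CC^7$ for
every complex covector $\xi\neq0$ on $\RR^7$. So is the map
$V\mapsto\xi\wedge(\io_V\Om_0)|_H$, for every complex covector
$\xi\neq0$ on $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $G$ is transitive on hyperplanes, the stabilizer of $H$ in $\GL(n)$
acts transitively on $\cO$. This gives the first assertion. For $n=8$
we have $w_0=\psi_0$, whose orbit is open. Let now $n=7$.

(i) We have
\[
\io_{e_1}\vp_0\wedge\io_{e_1}\psi_0
=(e^{23}+\om_1)\wedge(e^2\wedge\om_3-e^3\wedge\om_2)=0\,.
\]
By transitivity and polarization,
$\io_V\vp_0\wedge\io_{V'}\psi_0+\io_{V'}\vp_0\wedge\io_V\psi_0=0$ for
all $V,V'$. The forms $\chi=\xi\wedge\io_{V'}\vp_0$ span $\La^3$, and
equivariance gives $J\chi=\xi\wedge\io_{V'}\psi_0$. Thus
\eqref{identity} follows.

(ii) The pair $w_0$ consists of the real part of the standard complex
volume form of $\CC^3$ and of $\frac12\om^2$, with
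$\om:=e^{23}+\om_1$. Its infinitesimal stabilizer is
$\mathfrak{sl}(3,\CC)\cap\mathfrak{sp}(6,\RR)=\mathfrak{su}(3)$. So
$\cO_H$ has dimension 28, while $\dim\La_H=35$. The tangent space lies
in $\ker\ell$ by~\eqref{identity}. For $V\neq0$ the 2-form $\io_V\vp_0$
has rank 6, so it does not vanish on $H$. Therefore $\ell$ is onto.

(iii) If $\xi\wedge\io_V\vp_0=0$, then $\xi\otimes V$ belongs to
$\mathfrak g_2\otimes\CC$. It is then skew-symmetric of rank at most 1,
hence zero. Next, consider the linear map
$\operatorname{Hom}(H,\RR^7)\to\La_H$ that sends $\xi\otimes V$ to
$\xi\wedge(\io_V\Om_0)|_H$. Its image is $T_{w_0}\cO_H$, so its kernel
has dimension $42-28=14$. The kernel therefore consists of the
restrictions to $H$ of the elements of $\mathfrak g_2$. If
$\xi\otimes V$ is in the complexified kernel, skew-symmetry on $H$ gives
$V=ce_1$. Then $c\,\xi\wedge\om=0$, so $c=0$.
\end{proof}

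A first order linear differential operator with smooth coefficients is
of {\em finite type} if its symbol is injective at every nonzero complex
covector. Below, ``operator of order $-1$'' means a properly supported
pseudodifferential operator of that order.

\begin{lemma}\label{L.cone}
Let $A$ be an operator of finite type on an open subset of $\RR^m$.
\begin{enumerate}
\item The distributional solutions of $AV=0$ are smooth. On a connected
set, a solution that vanishes on a nonempty open subset is zero. If $A$
is homogeneous with constant coefficients, the solutions are polynomials
of bounded degree.
\item Let $\te$ be a cutoff function supported near a given point, let
$\Gamma$ be an open convex cone and let $\kappa>0$. There is an operator
$Q$ of order $-1$ such that $A^*Q-\te$ has order $-1$ and
\[
\supp Qf\subset\supp(\te f)+\overline{\Gamma\cap B_\kappa}\,.
\]
\end{enumerate}
\end{lemma}

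\begin{proof}
Let $a(x,\xi)$ be the symbol and fix $x_0$. The maximal minors of
$a(x_0,\xi)$ have no common complex zero other than $\xi=0$. By the
Nullstellensatz and Cramer's rule, there is some $k$ such that the map
$b(\xi)\mapsto b(\xi)a(x_0,\xi)$, from homogeneous matrix polynomials of
degree $k-1$ to those of degree $k$, is onto. This persists for $x$ near
$x_0$, so there we can write
\begin{equation}\label{prolong}
\pd^\ga=P_\ga A+P'_\ga\,,\qquad |\ga|=k\,,
\end{equation}
with differential operators $P_\ga,P'_\ga$ of order at most $k-1$. In
the homogeneous constant coefficient case one can take $P'_\ga=0$.
Solutions of $AV=0$ are smooth by ellipticity, and by~\eqref{prolong}
their $(k-1)$-jets satisfy a linear ODE along any curve. This
proves~(i).

Take $b\in C^\infty(\mathbb S^{m-1})$ of integral 1, supported in
$\Gamma$. Let $I_j$ be the convolution with $x_j|x|^{-m}b(x/|x|)$, cut
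off smoothly to the ball $B_{\kappa/k}$ (we may decrease $\kappa$). It
has order $-1$, and $\sum_j\pd_jI_j-1$ is smoothing. Taking the $k$th
power, so is $\sum_{|\ga|=k}\frac{k!}{\ga!}\pd^\ga I^\ga-1$. The
transpose of~\eqref{prolong} then shows that
$Q:=(-1)^k\sum_{|\ga|=k}\frac{k!}{\ga!}P_\ga^*I^\ga\te$ satisfies~(ii).
\end{proof}

Let $\Om=(\vp,\psi)$ take values in $\cO$ along a hypersurface $\Si$ of
a 7-manifold. By Lemma~\ref{L.alg}, the operator
\begin{equation}\label{defA}
\cA V:=d\big((\io_V\Om)|_\Si\big)\,,
\end{equation}
which acts on sections $V$ of $TM$ over $\Si$, is of finite type.

\section{Flexibility of the constraint equations in dimension seven}
\label{S.constraints}

In this section $n=7$, and we show that approximate solutions of the
constraint $w\in\cO_\Si$ can be corrected by exact forms.

Fix a smooth map $\cC$, from a neighborhood of $w_0$ in $\La_H$ to
$(\RR^7)^*$, whose zero set is $\cO_H$ and whose derivative at $w_0$ is
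$\ell$. We write
\[
\cC(w_0+w)=\ell(w)+q(w)+O(|w|^3)\,,
\]
with $q$ quadratic. A {\em wave} is an element of $\ker\ell$ of the form
$\xi\wedge v$, with $0\neq\xi\in H^*$. Lemma~\ref{L.waves} in the
Appendix states that $(\RR^7)^*$ is spanned by covectors $c$ such that
both $c$ and $-c$ are values of $q$ on waves. We start with a local
result on $H=\RR^6$.

\begin{lemma}\label{L.local}
For every $\eta>0$ there is some $\de>0$ with the following property.
If $w:\overline B_3\to\La_H$ is smooth and
$\|w-w_0\|_{H^5(B_3)}<\de$, there is a smooth potential $u$, supported
in $\overline B_2$ and with $\|du\|_{H^5}<\eta$, such that
$w+du\in\cO_H$ on $B_1$ and at every point where $w\in\cO_H$.
\end{lemma}

\begin{proof}
Let $\cY^k$ be the space of $(\RR^7)^*$-valued functions in $H^k(\RR^6)$
supported in $\overline B_2$. Let $\cX^k$ be the space of potentials in
$H^{k+1}(\RR^6)$ supported in $\overline B_2$.

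\step{Step 1: The linearized equation}
Up to signs, the transpose of $L_0u:=\ell(du)$ is the
operator~\eqref{defA} associated with $\Om_0$. Its kernel $\cK$ on $B_2$
is a finite-dimensional space of polynomials. We apply
Lemma~\ref{L.cone} with a partition of unity and with cones that point
into the ball. This gives an operator $Q$ of order $-1$ that maps
$\cY^k$ to $\cX^k$ and satisfies $L_0Q=1+T$ on $\cY^0$, with $T$ of
order $-1$.

Let $\cK^\perp\subset\cY^0$ be the annihilator of $\cK$. It contains
$L_0\cX^0$, and $L_0C^\infty_c(B_2)$ is dense in it. The range of $1+T$
is closed and of finite codimension. Hence there is a finite-dimensional
space $\cV\subset C_c^\infty(B_2)$ such that the map
$(f,v)\mapsto L_0(Qf+v)$ sends $\cY^0\times\cV$ onto $\cK^\perp$. Take a
bounded right inverse $g\mapsto(f,v)$ and set $Rg:=Qf+v$, so that
$L_0Rg=g$. Since $f=g-L_0v-Tf$, for every $k\geq0$ we have bounded
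operators
\begin{equation}\label{R}
R:\cK^\perp\cap\cY^k\to\cX^k\,,\qquad
R-Q:\cK^\perp\cap\cY^k\to\cX^{k+1}\,.
\end{equation}

\step{Step 2: The quadratic obstruction}
By Lemma~\ref{L.waves}, $\cK^*$ has a basis of the form
\[
\mu_j(V)=\int\te_j^2\,\langle c_j,V\rangle\,dx\,,\qquad
1\leq j\leq N\,,
\]
where $\te_j\in C^\infty_c(B_2)$ and $\pm c_j$ are values of $q$ on
waves. Choose waves $\xi_j\wedge v_j$, $1\leq j\leq 2N$, with
$q(\xi_j\wedge v_j)=c_j=-q(\xi_{N+j}\wedge v_{N+j})$ for $j\leq N$. We
can assume that the lengths $|\xi_j|$ are distinct. With
$\te_{N+j}:=\te_j$ and $\la$ large, set
\[
\tilde u_j:=\sqrt2\,\la^{-1}\te_j\sin(\la\xi_j\cdot x)\,v_j\,,\qquad
u_j:=\tilde u_j-RL_0\tilde u_j\,.
\]
Then $u_j$ is smooth and $L_0u_j=0$. As $L_0\tilde u_j=O(\la^{-1})$, we
also have
\[
du_j=\sqrt2\,\te_j\cos(\la\xi_j\cdot x)\,\xi_j\wedge v_j
+O_{L^2}(\la^{-1})\,.
\]
Write $u_y:=\sum_j y_ju_j$ for $y\in\RR^{2N}$. As $\la\to\infty$, the
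quadratic maps
\begin{equation}\label{quad}
\RR^{2N}\ni y\mapsto\int\langle q(du_y),\,\cdot\,\rangle\,dx\in\cK^*
\end{equation}
converge to $y\mapsto\sum_{j\leq N}(y_j^2-y_{N+j}^2)\mu_j$. The limit
has a regular zero (that is, a zero where the derivative is onto) at
$(1,\dots,1)$. We fix $\la$ so large that~\eqref{quad} has a regular
zero too.

\step{Step 3: The nonlinear equation}
For $g\in\cK^\perp\cap\cY^5$, let $u:=tu_y+t^2Rg$. The $\cY^5$-valued
map
\[
F_t(y,g):=t^{-2}\,\cC(w_0+du)
\]
extends smoothly to $t=0$, with $F_0(y,g)=g+q(du_y)$. By Step~2, $F_0$
has a regular zero. By the implicit function theorem, $F_t$ has a nearby
regular zero for small $t$. We fix $t>0$ so small that the corresponding
potential satisfies $\|du\|_{H^5}<\eta/2$.

Take $\te\in C_c^\infty(B_2)$ equal to 1 on $B_1$. The map
\[
(y,g)\mapsto t^{-2}\big[\cC(w+du)-(1-\te)\,\cC(w)\big]
\]
takes values in $\cY^5$. It tends to $F_t$ in $C^1$, near the zero of
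$F_t$, as $w\to w_0$ in $H^5(B_3)$. For small $\de$ it therefore has a
zero with $\|du\|_{H^5}<\eta$. Then $\cC(w+du)=(1-\te)\cC(w)$, which
gives the required inclusions.

It remains to see that $u$ is smooth. Set $\tilde g:=t^2g$ and
$\cC_1(w):=\cC(w)-\ell(w-w_0)$. The equation says that
$\tilde g+\cC_1(w+du)$ is smooth. We can assume that $\eta$ and $\de$
are small, so $\cC_1'(w+du)$ is small in $H^5$. Suppose that
$\tilde g\in H^k$ with $k\geq5$. By~\eqref{R},
$du-dQ\tilde g\in H^{k+1}$. Apply $D_h\pd^\ga$ to the equation, where
$D_h$ is a difference quotient and $|\ga|=k-5$. As $dQ$ has order zero,
this gives
\[
\|D_h\pd^\ga\tilde g\|_{H^5}\leq
C(\eta+\de)\|D_h\pd^\ga\tilde g\|_{H^5}+C_k\,,
\]
with $C$ independent of $k$ and $C_k$ independent of $h$. Hence
$\tilde g\in H^{k+1}$, and smoothness follows by induction.
\end{proof}

In the global statement, it is essential that $\de$ does not depend on
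the hypersurface or on the derivatives of the data.

\begin{proposition}\label{P.constraints}
For every $\eta>0$ there is some $\de>0$ with the following property.
Let $\Si$ be a closed hypersurface in a 7-manifold with a
$G_2$-structure $\bar\Om$, whose metric we use to measure norms. Let $w$
be a smooth section of $\La_\Si$ with $|w-\bar\Om|_\Si|<\de$ that takes
values in $\cO_\Si$ near a closed set $A\subset\Si$. Then there is a
smooth potential $u$ on $\Si$, vanishing near $A$, such that $|du|<\eta$
and $w+du\in\cO_\Si$ everywhere.
\end{proposition}

\begin{proof}
Let $Z$ be the closure of the set where $w\notin\cO_\Si$. For small
$r>0$, take a maximal $\frac r2$-separated subset $\{x_i\}$ of $Z$. At
each $x_i$, choose normal coordinates $z$ on $\Si$ in which
$\bar\Om|_\Si(x_i)=w_0$. We regard the coefficients of forms as
functions of $z/r\in B_3$, which preserves both exactness and the
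constraint. If $r$ is small enough, the following hold with constants
$C_0$ and $N_0$ that are independent of all the data:
\begin{itemize}
\item The balls $B(x_i,r)$ cover $Z$, and the closed balls of radius
$3r$ do not meet $A$.
\item $\|w-w_0\|_{H^5(B_3)}\leq C_0\de$ in every chart.
\item The balls $B(x_i,3r)$ split into $N_0$ families of disjoint balls.
\item Given forms supported in the balls of one family, each of
$H^5$ norm at most $\eta'$ in its own chart, their sum has $H^5$ norm at
most $C_0\eta'$ in every chart.
\end{itemize}
The last two items hold because the rescaled transition maps approach
Euclidean isometries as $r\to0$.

Let $\de_{N_0+1}$ be a small multiple of $\eta$. For $j=N_0,\dots,1$,
let $\de_j\leq\de_{j+1}/2$ be a constant provided by
Lemma~\ref{L.local} for the tolerance $\de_{j+1}/(2C_0)$. Take
$\de<\de_1/C_0$. We now apply Lemma~\ref{L.local} in all the balls of
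the first family, then in those of the second, and so on. Before the
$j$th stage, the current section is $\de_j$-close to $w_0$ in every
chart, so the lemma is applicable. No stage destroys the constraint at a
point where it already holds, so in the end it holds everywhere. The
total change is at most $2\de_{N_0+1}$ in $H^5(B_3)$ in every chart,
hence smaller than $\eta$ pointwise.
\end{proof}

\section{The approximation theorem}
\label{S.approx}

In this section we prove Theorem~\ref{T.approx}. We work in a connected
open neighborhood $M_0$ of $K$, and we denote by $W^+$ a connected open
neighborhood of $W$ where $\Om$ is torsion-free. Both may be shrunk when
needed. In harmonic coordinates on $W^+$ the metric is
analytic~\cite{DK}, and hence so is the parallel form $\Om$. Let $\tau$
be a defining function of $\Si$, taken as the normal coordinate of a
tubular neighborhood.

\subsection{The equation and its linearization}

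We write the condition $\Om\in\cO$ as $E(\Om)=0$. For $n=7$ we take
\[
E(\vp,\psi):=\psi-\Theta(\vp)\,.
\]
For $n=8$, let $\Phi$ be a $G$-structure on $M_0$ that equals $\Om$ on
$W^+\cup\Si$, obtained by projecting $\Om$ on $\cO$. Near $\Phi(x)$, the
orbit is the graph of a map from $T_{\Phi(x)}\cO$ to its orthogonal
complement for the metric of $\Phi$. We let $E$ be the normal component
minus the value of this map.

Let $Lu:=E'(\Om)\,du$ be the linearization. On $W^+$ it has analytic
coefficients. For $n=7$ we have $L(\al,\be)=d\be-Jd\al$, and we define
an operator on 4-forms by
\[
(\cB_\vp f)(V):=\io_V\vp\wedge df\,,\qquad \cB:=\cB_\vp\,.
\]
Its transpose for the wedge pairing is $\cB^*Y=-d\io_Y\vp$, which is
minus the Lie derivative of $\vp$. It is of finite type by
Lemma~\ref{L.alg}. For $n=8$ we set $\cB:=0$, with values in the zero
bundle. We denote principal symbols by $\si_L$, $\si_\cB$.

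\begin{lemma}\label{L.bianchi}
On $M_0$, the image of $\si_L(\xi)$ is the kernel of $\si_\cB(\xi)$ for
every real $\xi\neq0$. If $n=7$, any closed pair $(\vp',\psi')$ with
$\vp'$ positive satisfies
\begin{equation}\label{bianchi}
\cB_{\vp'}E(\vp',\psi')=0\,.
\end{equation}
\end{lemma}

\begin{proof}
The forms $\xi\wedge v$ are those that vanish on $H:=\ker\xi$. Hence,
at a point of $\cO$, the cokernel of $\si_L(\xi)$ is $\La_H/T\cO_H$. For
$n=8$ it is trivial on $K$ by Lemma~\ref{L.alg}, and therefore also near
$K$. For $n=7$ the symbols only depend on $\vp$, and the cokernel has
dimension 7. The symbol $\si_\cB(\xi)$ has rank 7, and
$\si_\cB\si_L=0$ by~\eqref{identity}. This proves exactness. Finally,
in coordinates, \eqref{identity} gives
\[
\io_V\vp'\wedge d\Theta(\vp')
=\sum_j dx^j\wedge\io_V\vp'\wedge J\pd_j\vp'
=-\io_V\Theta(\vp')\wedge d\vp'=0\,.\qedhere
\]
\end{proof}

We can now reduce to the case where $S:=E(\Om)$ is {\em flat} on $K$,
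meaning that it vanishes there to infinite order. This is the formal
solution of the Cauchy problem (compare~\cite{AMM}). Suppose that
$S=\tau^mf+O(\tau^{m+1})$, as is the case for $m=1$. Since $\cB S=0$, we
have $\si_\cB(d\tau)f=0$ on $\Si$. Thus $f=\si_L(d\tau)v$ for a smooth
$v$ that vanishes on $\Si\cap W^+$. Subtracting
$d(\tau^{m+1}v)/(m+1)$ from $\Om$ makes $S=O(\tau^{m+1})$. By Borel's
lemma, we can make $S$ flat on $K$ by adding to $\Om$ an exact form that
vanishes at the points of $\Si$ and near $W$. We assume that this has
been done.

For $n=7$, linearizing~\eqref{bianchi} gives
\begin{equation}\label{BL}
\big(\cB L(\al,\be)\big)(V)=-\io_Vd\al\wedge dS\,.
\end{equation}
So $\cB L$ is a first order operator whose coefficients are flat on $K$.

\subsection{The linear approximation theorem}

The next lemma plays the role that unique continuation has
in~\cite{EP}.

\begin{lemma}\label{L.dual}
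If a distribution $\chi$ is supported in $K$ and $L^*\chi=0$, then
$\chi=\cB^*Y$ for a distribution $Y$ supported in $K$. In particular,
$\chi=0$ if $n=8$.
\end{lemma}

\begin{proof}
If $n=8$, the symbol of $L^*$ is injective. Then $\chi$ is smooth, so it
is supported in $W$. It is also analytic on $W^+$, so it vanishes.

Let $n=7$. Then $\chi$ is a 3-form, and $L^*\chi=0$ means that
$d\chi=0$ and $d(J\chi)=0$. By~\eqref{BL}, $L^*\cB^*Y=0$ whenever $Y$ is
supported in $K$. On $W^+$ this holds for every $Y$.

\step{Step 1: The region $W^+$}
Take a small ball $B\subset W^+$ in analytic coordinates, and identify
bundles with their duals using the metric. We can solve the elliptic
equation $\cB\cB^*Y_1=\cB\chi$ on $B$. Then $\chi_1:=\chi-\cB^*Y_1$ is
annihilated by $L^*$ and by $\cB$. The operator $LL^*+\cB^*\cB$ is
elliptic by Lemma~\ref{L.bianchi}, so $\chi_1$ is analytic.

Suppose that $\chi$ is of the form $\cB^*Y$ on some nonempty open subset
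of $B$. There we have $\chi_1=\cB^*Y_2$, with $Y_2$ smooth. This
equation determines the Lie derivative of the metric along $Y_2$. By the
usual prolongation of the Killing equation, $(Y_2,\nabla Y_2)$ satisfies
along every curve an inhomogeneous linear ODE, whose coefficients are
analytic on all of $B$. Integrating it along the segments that issue
from a point of the subset, we get an analytic field $Y_3$ on $B$ that
equals $Y_2$ near that point. By analyticity, $\cB^*Y_3=\chi_1$ on $B$.
Thus $\chi$ is of the form $\cB^*Y$ on the whole ball.

Now $W^+$ is connected and $\chi$ vanishes on $W^+\backslash K$, so
$\chi$ is locally of the form $\cB^*Y$ throughout $W^+$. Two local
solutions differ by a Killing field, so they coincide. We obtain a
single $Y$ on $W^+$, which vanishes outside $K$. Let
$\te\in C_c^\infty(W^+)$ be equal to 1 near $W$. After subtracting
$\cB^*(\te Y)$, we can assume that $\chi$ is supported in $\Si$ and
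vanishes near $W$.

\step{Step 2: The hypersurface}
Write $\chi=\sum_{j=0}^m\chi_j\,\de^{(j)}(\tau)$, where the $\chi_j$ are
distributions on $\Si$. The most singular term of $L^*\chi=0$ shows that
$\chi_m$ is in the kernel of $\si_L(d\tau)^*$. This is the image of the
injective map $\si_\cB(d\tau)^*$. Hence $\chi_m=d\tau\wedge\io_V\vp$ for
a distribution $V$ on $\Si$ that vanishes near $\Si\cap W$. If $m\geq1$,
adding $\cB^*(V\de^{(m-1)}(\tau))$ to $\chi$ lowers $m$ and preserves
our assumptions. We may thus assume that $m=0$, so that
\[
\chi=d\tau\wedge\io_V\vp\;\de(\tau)\,,\qquad
J\chi=d\tau\wedge\io_V\psi\;\de(\tau)\,.
\]
These are closed precisely when $\cA V=0$, with $\cA$ as
in~\eqref{defA}. Since $V$ vanishes on a nonempty open subset of the
connected manifold $\Si$, Lemma~\ref{L.cone} gives $V=0$.
\end{proof}

Fix a compact domain $D\subset M_0$ with smooth boundary that contains
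$K$ in its interior, and a large integer $s$. We write $\|\cdot\|_s$ for
the norm of $H^s(D)$. Let $r$ be a defining function with
$W=\{r\leq0\}$, and for small $\ep>0$ set
\[
U_\ep:=\{r<\ep\}\cup\{|\tau|<\ep\}\,,\qquad
\|f\|_{s,\ep}:=\inf\big\{\|F\|_s: F=f\text{ on }U_\ep\big\}\,.
\]
This seminorm decreases when $\ep$ does. Cutting off at scale $\ep$
shows that a smooth section that is flat on $K$ is a $C^\infty$ limit of
sections that vanish near $K$. In particular,
\begin{equation}\label{Ssmall}
\lim_{\ep\to0}\|S\|_{s,\ep}=0\,.
\end{equation}

\begin{proposition}\label{P.linear}
There is a constant $C$ such that, for every small enough $\ep>0$ and
every $f\in H^s(D)$, one can find a potential $u$ with
\[
\|u\|_{s+1}\leq C\|f\|_{s,\ep}\,,\qquad
\|Lu-f\|_{s,\ep}\leq\tfrac14\|f\|_{s,\ep}+C\|\cB f\|_{s-1,\ep}\,.
\]
\end{proposition}

\begin{proof}
All the constants will be independent of $\ep$ and $f$.

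\step{Step 1: A density result}
Let $Z$ be the closure in $H^{s-1}(D)$ of the sections that vanish near
$K$. We claim that any $g\in H^s(D)$ with $\cB g\in Z$ is an $H^s$ limit
of sections $Lv+z$, where $v$ is smooth and $z$ vanishes near $K$.

Indeed, a functional $\chi\in H^{-s}$ that annihilates all these
sections is supported in $K$ and satisfies $L^*\chi=0$. By
Lemma~\ref{L.dual}, $\chi=\cB^*Y$ with $\supp Y\subset K$, and
$Y\in H^{1-s}$ by ellipticity. Then $Y$ annihilates $Z$, so
$\langle\chi,g\rangle=\langle Y,\cB g\rangle=0$. The claim follows from
the Hahn--Banach theorem.

\step{Step 2: The case where $\cB f=0$ on $U_\ep$}
By homogeneity, and after changing $f$ outside $U_\ep$, we can assume
that $\|f\|_{s,\ep}=1$, that $\|f\|_s\leq C$ and that $f$ is supported
in a fixed compact subset of the interior of $D$.

Each point has a neighborhood, with suitable coordinates, in which the
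complement of $U_\ep$ is for all small $\ep$ either empty, everything,
or one of the sets
\[
\{x_1\geq\ep\}\,,\qquad\{|x_2|\geq\ep\}\,,\qquad
\{x_1\geq\ep,\ |x_2|\geq\ep\}\,.
\]
Here we use that $\Si$ is transverse to $\pd W$. Localize $\cB f$ with a
fixed partition of unity. In the charts that meet $\Si$, split it into
its parts in $\{x_2>0\}$ and $\{x_2<0\}$; this does not increase the
$H^{s-1}$ norm. Apply to each piece the operator of Lemma~\ref{L.cone}
for $A=\cB^*$, with the cone $\{x_1>0,\ \pm x_2>0\}$ and a small fixed
$\kappa$. Adding the results, we obtain a section $z$ such that
\[
z=0\ \text{ on }U_\ep\,,\qquad \|z\|_s\leq C\,,\qquad
\|\cB(f-z)\|_s\leq C\,.
\]
(For $n=8$, simply take $z:=0$.)

By the exactness of the symbol sequence, there are operators $R,R'$ of
order $-1$ such that $LR+R'\cB-1$ has order $-1$. Set $u_1:=R(f-z)$ and
$g:=Lu_1-(f-z)$. Then $\|u_1\|_{s+1}\leq C$ and
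$\|g\|_{s+1}\leq C_1$, for a fixed constant $C_1$. Moreover,
\[
\cB g=\cB Lu_1-\cB f+\cB z\in Z
\]
by~\eqref{BL}. The set of all $g$ with $\|g\|_{s+1}\leq C_1$ and
$\cB g\in Z$ is compact in $H^s(D)$, and it does not depend on $\ep$. By
Step~1, there are finitely many smooth potentials $v_i$ and some
$\ep_1>0$ such that every $g$ in this set satisfies
$\|g-Lv_i\|_{s,\ep_1}<\frac14$ for some $i$. For $\ep<\ep_1$, the
potential $u:=u_1-v_i$ has the required properties.

\step{Step 3: The general case}
The operator $\cB:H^s(D)\to H^{s-1}(D)$ has a right parametrix, so its
range is closed. An element of the annihilator of the range is a
solution of $\cB^*Y=0$ on $M_0$ supported in $D$, which is zero by
Lemma~\ref{L.cone}. Thus $\cB$ is onto. We can then find $f'$ with
$\cB f'=\cB f$ on $U_\ep$ and
\[
\|f'\|_s\leq C\|\cB f\|_{s-1,\ep}\leq C\|f\|_{s,\ep}\,.
\]
It suffices to apply Step~2 to $f-f'$.
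\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Theorem~\ref{T.approx}]
We take $s$ so large that $H^s\subset C^{k+3}$.

\step{Step 1: An iteration}
Starting from $u_0:=0$, set $f_j:=E(\Om+du_j)$ and
$m_j:=\|f_j\|_{s,\ep}$. Let $v_j$ be the potential that
Proposition~\ref{P.linear} associates with $f_j$, and define
$u_{j+1}:=u_j-v_j$.

Suppose that $\|u_j\|_{s+1}$ and $\|v_j\|_{s+1}$ are at most a small
constant $\kappa$. If $n=7$ and $u_j=(\al_j,\be_j)$, the
identity~\eqref{bianchi} gives
$(\cB f_j)(V)=-\io_Vd\al_j\wedge df_j$. Therefore, in both dimensions,
\[
\|\cB f_j\|_{s-1,\ep}\leq C\kappa\,m_j\,.
\]
By Taylor's formula in the algebra $H^s(D)$,
\[
\|f_{j+1}-f_j+Lv_j\|_s\leq C\kappa\|v_j\|_{s+1}\leq C\kappa\,m_j\,.
\]
Thus $m_{j+1}\leq(\frac14+C\kappa)m_j\leq\frac12m_j$, provided that
$\kappa$ is small, independently of $\ep$. By~\eqref{Ssmall}, $m_0$ is
as small as we wish for small $\ep$. Since $\|v_j\|_{s+1}\leq Cm_j$, the
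assumed bounds then hold for all $j$ by induction. The $u_j$ converge to
a potential $u$ such that
\[
E(\Om+du)=0\ \text{ on }U_\ep\,,\qquad
\|u\|_{s+1}\leq 2C\|S\|_{s,\ep}\,.
\]

\step{Step 2: Regularity}
The form $\Om+du$ is a torsion-free structure of class $C^{k+3}$ on
$U_\ep$. Harmonic coordinates define an analytic atlas on $U_\ep$, which
is $C^{k+1}$-compatible with the original one, and in which the
Ricci-flat metric and the parallel form are analytic~\cite{DK}. The
identity can be approximated in the strong $C^{k+1}$ topology by a
diffeomorphism $F$ of $U_\ep$ that is smooth from the original atlas to
the new one~\cite[Chapter 2]{Hirsch}. Then $\Om':=F^*(\Om+du)$ is
smooth, torsion-free and as close to $\Om+du$ in $C^k(K)$ as we wish.
As $F$ is homotopic to the identity, $\Om'$ and $\Om$ have the same
periods.
\end{proof}

\section{Torsion-free structures on open manifolds}
\label{S.proof}

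In this section we prove Theorem~\ref{T.main}. We need two results from
differential topology.
\begin{enumerate}
\item[(A)] {\em Compression} \cite[\S4.3]{EM}. An open manifold has a
smooth triangulation such that, for any neighborhood $U$ of the
$(n-1)$-skeleton, the identity is isotopic through embeddings to an
embedding with image in $U$.
\item[(B)] {\em Holonomic approximation} \cite[\S3.1]{EM}. Let $P$ be a
polyhedron of positive codimension. Let $F$ be a section of the bundle
of 1-jets of a vector bundle, defined near $P$ and holonomic near a
subpolyhedron $P'$. Then there are an arbitrarily $C^0$-small diffeotopy
$h_t$, fixed near $P'$, and a holonomic section near $h_1(P)$ that is
arbitrarily $C^0$-close to $F$ and equals $F$ near $P'$.
\end{enumerate}
Fix a closed section $\Om^\flat$ of $\La$ in the class $a$ and a
triangulation as in~(A). Enumerate the $(n-1)$-simplices so that each
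one, except for the first, meets an earlier one. The $j$th simplex is
contained in a smoothly embedded two-sided sphere $\Si_j$: thicken it to
a chart, and take the boundary of a smooth convex body with a flat face
that contains it.

\subsubsection*{Step 1: A local solution with robust properties}

Let $X$ be one of Joyce's compact simply connected manifolds with
holonomy $G$~\cite{Joyce}. A Killing field on $X$ is parallel by
Bochner's formula, hence zero. We recall some facts about a connected
analytic Riemannian manifold~\cite{Nomizu,KN}. Germs of Killing fields
extend along all paths. A 1-jet at a point extends to a Killing germ if
and only if it is skew-symmetric and annihilates all the covariant
derivatives of the curvature there. The holonomy algebra is spanned by
the values of these derivatives at any one point.

It follows that $X$ has no local Killing fields. Furthermore, there is a
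finite $k_0$ such that any torsion-free structure on a connected
manifold whose $k_0$-jet at one point is close enough to a jet of $X$
has holonomy $G$ and no local Killing fields.

Let $p$ be a point of the first simplex. Identify a neighborhood of $p$
with an open subset of $X$, in such a way that the given structure and
that of $X$ agree at $p$. After a homotopy, they agree near $p$. We call
the resulting $G$-structure $\Om_1$, and let $W_1$ be a small closed
ball around $p$ whose boundary is transverse to $\Si_1$.

\subsubsection*{Step 2: Extension along a sphere}

Suppose that we have a $G$-structure $\Om_j$ on $M$ and a compact
connected domain $W_j\ni p$ such that:
\begin{enumerate}
\item $W_j$ contains $\Si_1,\dots,\Si_{j-1}$ in its interior, and
$\pd W_j$ is smooth and transverse to $\Si_j$.
\item $\Om_j-\Om^\flat$ is exact near $W_j$. In particular, $\Om_j$ is
torsion-free there.
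\item The $k_0$-jet of $\Om_j$ at $p$ satisfies the open condition of
Step~1.
\end{enumerate}
Note that $\Si_j$ meets $W_j$. We claim that, for any $\eta_j>0$, there
is a pair $(\Om_{j+1},W_{j+1})$ with the same properties such that $W_j$
is in the interior of $W_{j+1}$,
\[
\|\Om_{j+1}-\Om_j\|_{C^{j+k_0}(W_j)}<\eta_j\,,
\]
and $\Om_j$ is joined to $\Om_{j+1}$ by a homotopy that stays
$\eta_j$-close to $\Om_j$ on $W_j$. We drop the subscript $j$ from $W$
and $\Si$.

Write $\Om_j=\Om^\flat+du$ near a slightly larger domain $W'$, with
$\pd W'$ transverse to $\Si$. The map that sends the 1-jet of a
potential to its exterior derivative is a surjective bundle map. Hence
the 1-jet of $u$ extends to a section of the jet bundle whose formal
exterior derivative is $\Om_j-\Om^\flat$. We apply~(B) with $P:=\Si$ and
$P':=\Si\cap W'$. As $h_t(\Si\backslash P')$ stays away from $W$, we can
assume that $h_t$ is the identity near $W$. Set
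$\bar\Om:=h_1^*\Om_j$. Pulling back by $h_1$, we get a closed form
$\hat\Om$ near $K=W\cup\Si$ that is cohomologous to $\Om^\flat$, equals
$\bar\Om=\Om_j$ near $W$ and satisfies
\[
|\hat\Om-\bar\Om|<\de\quad\text{at the points of }\Si\,.
\]
The norm is that of the metric of $\bar\Om$, and $\de>0$ is at our
disposal.

Let $\eta>0$ be small, depending only on $n$. For small $\de$, there is
a potential $u'$ on $\Si$, vanishing near $\Si\cap W$, such that
$|du'|<\eta$ and
\[
w:=\hat\Om|_\Si+du'\in\cO_\Si\,.
\]
This is Proposition~\ref{P.constraints} if $n=7$. If $n=8$, the set
$\cO_\Si$ is open and we take $u':=0$.

For $x\in\Si$, let $\Om''(x)$ be the element of $\cO$ closest to
$\bar\Om(x)$ among those that restrict to $w(x)$. Since the restriction
is a submersion (Lemma~\ref{L.alg}), $\Om''$ is well defined and smooth,
and $|\Om''-\bar\Om|\leq C(\de+\eta)$ with $C$ depending only on $n$. It
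equals $\hat\Om$ near $\Si\cap W$. Extend forms from $\Si$ to a tubular
neighborhood by pulling back with the projection. Along $\Si$ we have
$\Om''-\hat\Om-du'=d\tau\wedge v$, for a form $v$ on $\Si$ that vanishes
near $\Si\cap W$. The closed form
\[
\hat\Om+d(u'+\tau v)
\]
is then well defined on a thin neighborhood of $K$. It equals $\Om_j$
near $W$ and $\Om''$ along $\Si$. By~(iii), it satisfies the hypotheses
of Theorem~\ref{T.approx}.

The theorem yields a torsion-free structure $\Om'$ near $K$. It is
cohomologous to $\Om^\flat$, arbitrarily close to $\Om_j$ in
$C^{j+k_0}(W)$, and $C(\de+\eta)$-close to $\bar\Om$ on a neighborhood
of $K$. Let $\te$ be a cutoff supported in this neighborhood and equal
to 1 near $K$. The nearest point projections on $\cO$ of
$\bar\Om+t\te(\Om'-\bar\Om)$, $t\in[0,1]$, give a homotopy from
$\bar\Om$ to a $G$-structure $\Om_{j+1}$ that equals $\Om'$ near $K$.
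The homotopy $h_t^*\Om_j$ from $\Om_j$ to $\bar\Om$ is constant on $W$.
By Sard's theorem, there is a small neighborhood $W_{j+1}$ of $K$ that
satisfies~(i). The claim is proved.

\subsubsection*{Step 3: Construction of the global solution}

The set $U:=\bigcup_jW_j$ is a connected open neighborhood of the
$(n-1)$-skeleton. We choose each $\eta_j$ small enough in terms of the
previous steps. Then $\Om_j$ converges in $C^\infty_{\mathrm{loc}}(U)$
to a torsion-free $G$-structure $\Om_\infty$ whose jet at $p$ still
satisfies the condition of Step~1. The concatenation of the homotopies
converges locally uniformly on $U$, so $\Om_\infty$ is homotopic to
$\Om_1|_U$. Every cycle in $U$ lies in some $W_j$, so
$\Om_\infty-\Om^\flat$ has zero periods and is exact.

By~(A), there is an embedding $F:M\to U$ isotopic to the identity of
$M$. The structure $\Om:=F^*\Om_\infty$ is torsion-free. It is homotopic
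to $F^*\Om_1$, hence to the given structure, and its class is $F^*a=a$.
By analyticity, the holonomy algebra of every connected open subset of
$U$ is that of $G$. As $G$ is connected and contains the holonomy group
of $\Om$, the two groups are equal. Theorem~\ref{T.main} follows.\qed

\section{Consequences and limitations}
\label{S.remarks}

\subsection{Spin manifolds}

Let us prove Corollary~\ref{C.spin}. Since $G$ is connected and simply
connected, a $G$-structure induces an orientation and a spin structure.
Conversely, let $M$ be open and spin. Its real spinor bundle (of
positive spinors, if $n=8$) has rank 8, and $M$ has the homotopy type of
a complex of dimension at most 7. So there is a unit spinor field, whose
stabilizer is $G$~\cite{Joyce}. This gives a $G$-structure, to which
Theorem~\ref{T.main} applies.

In particular, every closed connected spin manifold of dimension 7 or 8
has a metric with holonomy $G$ on the complement of one point. None of
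the known obstructions for closed manifolds survives the removal of the
point. For instance, on a closed manifold with holonomy $G_2$ the
quadratic form $b\mapsto\int b^2\wedge\vp$ on $H^2$ is
definite~\cite{Joyce}. This rules out $K3\times\mathbb S^3$, while its
punctured version has holonomy $G_2$ metrics with both $\vp$ and $\psi$
exact.

\subsection{Half-flat structures}

An $\SU(3)$-structure $(\om,\rho)$ on a 6-manifold, with $\rho$ the real
part of the complex volume form, is {\em half-flat} if $d\rho=0$ and
$d(\om^2)=0$. The following is an analog in dimension 6 of the existence
theorem for coclosed $G_2$-structures in~\cite{CN}.

\begin{corollary}
Every $\SU(3)$-structure on a connected 6-manifold $Y$, closed or not,
is homotopic to a half-flat one with prescribed classes $[\rho]$ and
$[\om^2]$. In particular, every spin 6-manifold has a half-flat
structure.
\end{corollary}

\begin{proof}
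Apply Theorem~\ref{T.main} to the structure $\vp=dt\wedge\om+\rho$ on
$Y\times\RR$, and restrict the homotopy to $Y\times\{0\}$. A spin
6-manifold has an $\SU(3)$-structure because its real spinor bundle has
rank~8.
\end{proof}

\subsection{Completeness}

One cannot require the metric in Theorem~\ref{T.main} to be complete. If
$M$ has two ends, a complete Ricci-flat metric splits off a
line~\cite{CG}, so its holonomy is not $G$. Our method says nothing
about which manifolds carry complete metrics with holonomy $G$, and in
particular it does not address the closed case.

\appendix

\section{The quadratic part of the constraints}

We use the notation of Section~\ref{S.constraints}.

\begin{lemma}\label{L.waves}
The covectors $c$ such that both $c$ and $-c$ are values of $q$ on waves
span $(\RR^7)^*$.
\end{lemma}

\begin{proof}
If $w_0+tw+t^2w'+O(t^3)$ is a curve in $\cO_H$, then $\ell(w)=0$ and
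$q(w)=-\ell(w')$. Hence the restriction of $q$ to $\ker\ell$ is
equivariant under $\SU(3)$, the stabilizer of $e_1$ in $G_2$.

On $\RR^4=\operatorname{span}\{e_4,\dots,e_7\}$, the wedge product
defines an inner product of signature $(3,3)$ on 2-forms. We normalize
it so that $\om_1,\om_2,\om_3$ are orthonormal. The form
$\nu:=e^{45}-e^{67}$ is orthogonal to them and has square $-1$. Take
2-forms $\nu_1,\nu_2$ close to $\om_1,\om_2$ that are orthogonal to each
other and to $\om_3$, and that have the same length $l$. Then
\[
\big(e^2\wedge\nu_2+e^3\wedge\om_3,\ e^{4567}+e^{23}\wedge\nu_1\big)
\in\cO_H\,.
\]
Indeed, $\mathrm{SL}(4,\RR)$ acts on 2-forms as $\mathrm{SO}_0(3,3)$, so
one of its elements maps $(\om_1,\om_2,\om_3)$ to
$(\nu_1/l,\nu_2/l,\om_3)$. It then suffices to multiply $e^2$ by $l$.

Given $x,y\in\RR$, these conditions are satisfied by a curve of the form
\[
\nu_1=\om_1+tx\,\nu\,,\qquad
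\nu_2=\om_2+ty\,\nu+t^2\Big(xy\,\om_1+\frac{y^2-x^2}2\,\om_2\Big)
+O(t^4)\,.
\]
Therefore $w:=e^2\wedge(y\,\nu,\ x\,e^3\wedge\nu)$ is a wave, and
\[
q(w)=-xy\;\ell(e^2\wedge\om_1,0)
-\frac{y^2-x^2}2\;\ell(e^2\wedge\om_2,0)\,.
\]
The map $(x,y)\mapsto(xy,\frac12(y^2-x^2))$ is onto $\RR^2$. So the
values of $q$ on waves include the linear span of
$\ell(e^2\wedge\om_1,0)$ and $\ell(e^2\wedge\om_2,0)$, as well as its
images under $\SU(3)$.

The common annihilator of these subspaces is an $\SU(3)$-invariant
subspace of $\RR^7=\RR e_1\oplus H$. We have
\[
(\io_{e_1}\psi_0)|_H=e^2\wedge\om_3-e^3\wedge\om_2\,,\qquad
(\io_{e_2}\psi_0)|_H=e^3\wedge\om_1\,.
\]
Hence $\langle\ell(e^2\wedge\om_2,0),e_1\rangle\neq0$ and
$\langle\ell(e^2\wedge\om_1,0),e_2\rangle\neq0$, so the annihilator
contains neither $e_1$ nor $e_2$. As $\RR e_1$ and $H$ are inequivalent
irreducible representations, it is zero.
\end{proof}

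\end{document}
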